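\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\oF}{\overline{\mathbb{F}}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Th}{\mathcal{T}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Kt}{\mathrm{Kt}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
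\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{punkt}[theorem]{$\!\!$}

\begin{document}
\title{There is a Weil cohomology theory with {\it real and quaternionic} coefficients over $\oF_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Real and quaternionic structures over $\oF_p$} \label{sec:1}

The endomorphism algebra of a supersingular elliptic curve is a definite quaternion algebra, so it has no two-dimensional real representation. This is Serre's reason why varieties over $\oF_p$ have no Weil cohomology with coefficients in $\R$. The obstruction disappears if the odd cohomology is allowed to be quaternionic. Thus one is led to Kottwitz' category $\Kt_{\R}$ of finite dimensional $\Z$-graded complex vector spaces with a graded antilinear map $\sigma$ whose square is $(-1)^k$ in degree $k$, and to its $\Z/2$-graded variant $K_{\R}$.

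Scholze \cite[Conjecture 9.5]{Sch} predicts a Weil cohomology over $\oF_p$ with values in the global Kottwitz category $\Kt_{\Q}$. At the finite places it should give $l$-adic and crystalline cohomology. At the real place it should give a new theory, with values in $\Kt_{\R}$. Deninger \cite{D2} found a counterpart of Serre's obstruction for number rings, and he suggests $K_{\R}$ as the target of his conjectural cohomology for them. He also asks for a star operator which turns the cup-product into a scalar product, as in Serre's K\"ahler analogue of the Weil conjectures \cite{S}. By a remark of Milne recorded in \cite{D2}, the standard conjectures together with \cite[Theorem 4.29]{DM} would give a $K_{\R}$-valued theory over $\oF_p$.

This route is available for special varieties. The Hodge standard conjecture was proved for abelian fourfolds in \cite{Anc} and for squares of K3 surfaces in \cite{IIK}. For all abelian varieties it follows from \cite{M1} and the recent preprint \cite{O}, see \cite{M2}. For general varieties, numerical motives form a Tannakian category by \cite{J} and \cite{KM}. Its fibre functors are Weil cohomologies, but this gives neither a real structure, nor positivity, nor the Lefschetz theorems. (A proof of the Tate conjecture, which would reduce the general case to abelian varieties, has been announced in \cite{Su}. We make no use of it, and the later report \cite{M2} treats that conjecture as open.)

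In this note we construct the theory at the real place unconditionally, for all smooth projective varieties, together with its scalar product. Consider a Weil cohomology $\Hh^{\bullet}$ with coefficients in $\C$, so that we have Poincar\'e duality with trace maps $\int$, the K\"unneth formula and cycle classes \cite{K1}. We want the following additional properties.

\begin{punkt} \label{1.1}
Each $\Hh^k(X)$ carries an antilinear map $\sigma$ with $\sigma^2=(-1)^k$. It commutes with pull-backs and fixes the cycle classes, and we have $\sigma(x\cup y)=\sigma x\cup\sigma y$ and $\int\sigma x=\overline{\int x}$. In other words, the theory takes values in $\Kt_{\R}$.
\end{punkt}

\begin{punkt} \label{1.2}
The dimension of $\Hh^k(X)$ is the $k$-th $l$-adic Betti number. An algebraic correspondence of degree zero has the same characteristic polynomial on $\Hh^k(X)$ as on $H^k(X,\Q_l)$. (The latter has rational coefficients by \cite{KM}.)
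\end{punkt}

\begin{punkt} \label{1.3}
The weak and the hard Lefschetz theorem hold.
\end{punkt}

Let $X$ be connected of dimension $n$ with an ample class $L$. In any theory satisfying hard Lefschetz, a linear involution $\ast$ is defined by
\begin{equation} \label{eq:star}
\ast(L^jx)=(-1)^{i(i+1)/2}\,\frac{j!}{(n-i-j)!}\,L^{n-i-j}x
\end{equation}
for $x$ primitive of degree $i$ and $0\le j\le n-i$.

\begin{punkt} \label{1.4}
For every ample class $L$ and every $k$, the formula
\[
\langle x,y\rangle=\int x\cup\ast\,\sigma y
\]
defines a positive definite hermitian form on the whole space $\Hh^k(X)$.
\end{punkt}

\begin{theorem} \label{main}
For every prime $p$ there is a Weil cohomology theory $\Hh^{\bullet}$ for the smooth projective varieties over $\oF_p$ with properties \ref{1.1}--\ref{1.4}.
\end{theorem}

The proof starts from $l$-adic cohomology. After inverting the Lefschetz operators, intersection numbers lie in a certain ring $R\subset\oQ_l$. We do not determine $R$. Instead we show that it has a homomorphism to $\R$ under which all the numbers $\int x\cup\ast x$ become non-negative. The main point is that no sum of such numbers is $-1$. From a relation of this kind we construct a pure perverse sheaf on a surface, and two ample classes whose ratio has an imaginary quadratic eigenvalue on its cohomology. This contradicts hard Lefschetz over a high power of the surface. These steps occupy sections \ref{sec:3}--\ref{sec:5}. In section \ref{sec:6} the theorem of Doplicher and Roberts turns the positivity into Hilbert spaces. Some consequences are discussed in section \ref{sec:7}.

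Several of the tools are borrowed. Inverting the Lefschetz operators is the idea behind Andr\'e's motivated cycles \cite{A}, of which we use a variant. Detecting a primitive class on a singular hypersurface through a cycle follows Thomas \cite{T}. Lemma \ref{4.1} is essentially Kleiman's \cite{K2}, and the projective bundle in the proof of Lemma \ref{3.2} is the device of Bloch and Gieseker \cite{BG}.

\section{Lefschetz decompositions} \label{sec:2}

Varieties are over $\oF_p$, and unless stated otherwise they are smooth, projective and connected. We fix a prime $l\ne p$, trivialize the Tate twist, and write $H(X)=\bigoplus_kH^k(X)$ for \'etale cohomology with coefficients in $\oQ_l$. Homology means Borel--Moore homology. A class is \emph{algebraic} if it is a $\Q$-linear combination of cycle classes. A \emph{polarization} is the class $L$ of an ample $\Q$-divisor. Products are polarized by $L\otimes1+1\otimes L'$, and projective spaces by the hyperplane class $h$.

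By the hard Lefschetz theorem \cite{De}, the operator $L$ is part of an $\mathfrak{sl}_2$-action on $H(X)$, with lowering operator $\Lambda$. Let $P^i(X)$ be the primitive part of $H^i(X)$. We set
\[
(x,y)=\int x\cup\ast y\qquad\text{and}\qquad Q(x)=(x,x)\; .
\]

\begin{punkt} \label{2.1}
The form $(\ ,\ )$ is non-degenerate, symmetric in even degrees and alternating in odd degrees. The spaces $L^jP^i(X)$ are mutually orthogonal. For $x,y\in P^i(X)$ and $j\le\dim X-i$, the number $(L^jx,L^jy)$ is $(x,y)$ times a positive rational constant. On a product we have
\[
(x\otimes x',y\otimes y')=(x,y)\,(x',y')\; .
\]
Indeed, \eqref{eq:star} says that $\ast=(-1)^{k(k+1)/2}w$ on $H^k(X)$, where $w=e^Le^{-\Lambda}e^L$. The operator $w$ is compatible with tensor products, and in degrees $k,k'$ the resulting sign $(-1)^{kk'}$ cancels the sign from the cup-product.
\end{punkt}

\begin{punkt} \label{2.2}
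Call a graded $\Q$-subspace of the even cohomology of a polarized variety \emph{standard} if it is stable under $L$ and $\Lambda$, and if $(\ ,\ )$ is $\Q$-valued and positive definite on it. An example is $\Q[L]$. By \ref{2.1}, tensor products of standard subspaces are standard. A class $\Delta$ is called standard if it is non-zero, homogeneous and contained in a standard subspace. Then $Q(\Delta)\in\Q_{>0}$, and the non-zero primitive components of $\Delta$ are standard as well.
\end{punkt}

\begin{punkt} \label{2.3}
For $x\in P^i(X)$ with $i$ even, put $m=\dim X-i$ and
\[
x^{\sharp}=\sum_{j=0}^m(-1)^jL^jx\otimes h^{m-j}\in H(X\times\Pp^m)\; .
\]
This class has middle degree, it is primitive, and $Q(x^{\sharp})=(m+1)!\,Q(x)$.
\end{punkt}

\begin{punkt} \label{2.4}
Let $n=\dim X$ be even and positive. Then there are standard algebraic classes $s$ on $\Pp^n\times\Pp^n$ and $e$ on $X\times\Pp^n\times\Pp^n$, both primitive of middle degree, such that $e$ is orthogonal to $P^n(X)\otimes s$.

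Namely, take $s=1^{\sharp}$ for $1\in H^0(\Pp^n)$. The standard subspace $\Q[L]\otimes\Q[h]$ of $H(X\times\Pp^n)$ has larger dimension in degree $n$ than in degree $n-2$. Hence it contains a primitive class $t\ne0$ of degree $n$, and we take $e=t^{\sharp}$. The orthogonality holds because $P^n(X)$ is orthogonal to $\Q[L]$.
\end{punkt}

\section{Ample classes on a surface} \label{sec:3}

A number is called \emph{imaginary quadratic} if it generates an imaginary quadratic field over $\Q$. The permanent of a square matrix is $\per(a_{ij})=\sum_{\pi}\prod_ia_{i\pi(i)}$, the sum being over all permutations.

\begin{lemma} \label{3.1}
If $\lambda$ is imaginary quadratic, then there is a square matrix with entries in $\Q_{>0}+\Q_{>0}\lambda$ whose permanent is zero.
\end{lemma}

\begin{proof}
Embed $\Q(\lambda)$ into $\C$. The set $\Q_{>0}+\Q_{>0}\lambda$ is the intersection of $\Q(\lambda)$ with the open sector $S=\R_{>0}+\R_{>0}\lambda$, and it is dense in $S$. For large $N$, every non-zero complex number is a product of $N$ elements of $S$. So there are $s_i,s_i'\in S$ with $s_1\cdots s_N+s_1'\cdots s_N'=0$. Consider the $N\times N$ matrix with $a_{ii}=s_i$ and $a_{i,i+1}=s_i'$, indices taken modulo $N$, and with zeroes elsewhere. Its permanent vanishes.

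Write $\per=a_{11}U+U'$, where the polynomials $U$ and $U'$ do not involve $a_{11}$. At our matrix $U=s_2\cdots s_N\neq0$. Replace all entries other than $a_{11}$ by nearby elements of $S\cap\Q(\lambda)$, which is possible since $0$ lies in the closure of $S$. Then $-U'/U$ lies in $\Q(\lambda)$ and is close to $s_1$, hence in $S$. Take it as the new $a_{11}$.
\end{proof}

We call a perverse sheaf over $\oF_p$ pure if it comes from a pure perverse sheaf over a finite field. External products and shifted smooth pull-backs of pure perverse sheaves are again such. We use two theorems from \cite[\S\,5.4]{BBD}.
\begin{itemize}
\item Hard Lefschetz: if $\Ph$ is pure perverse on a projective variety $B$ with an ample class $A$, then $A^j:H^{-j}(B,\Ph)\to H^j(B,\Ph)$ is bijective for all $j\ge0$.
\item Decomposition: the direct image of an intersection complex under a proper map is isomorphic to $\bigoplus_i\Ph_i[-i]$ with pure perverse sheaves $\Ph_i$.
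\end{itemize}
If $B$ is a surface, then $H^j(B,\Ph)=0$ for $|j|>2$ and every perverse sheaf $\Ph$.

\begin{lemma} \label{3.2}
Let $\Ph$ be a pure perverse sheaf on a surface $B$, and let $A_0,A_1$ be polarizations of $B$. Assume that $A_1u=\lambda A_0u$ for some $0\ne u\in H^{-1}(B,\Ph)$ and $\lambda\in\oQ_l$. Then $\lambda$ is not imaginary quadratic.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{3.1} gives $r_{ij},s_{ij}\in\Q_{>0}$ for $1\le i,j\le N$ with $\per(r_{ij}+s_{ij}\lambda)=0$. The classes
\[
D_i=\sum_j\pr_j^*(r_{ij}A_0+s_{ij}A_1)
\]
on $B^N$ are ample. After scaling they are classes of line bundles. A product of two divisor classes on $B$ kills $u$, because $H^3(B,\Ph)=0$. Therefore we have in $H^N(B^N,\Ph^{\boxtimes N})$
\[
D_1\cdots D_N\;u^{\otimes N}=\per(r_{ij}+s_{ij}\lambda)\,(A_0u)^{\otimes N}=0\; .
\]
Let $\pi:\Pp\to B^N$ be the bundle of quotient lines of $\bigoplus_i\mathcal{O}(D_i)$. Its tautological class $\xi$ is ample and satisfies $\prod_i(\xi-D_i)=0$. Let $c_j$ be the $j$-th elementary symmetric function of the $D_i$. The class
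\[
v=\sum_{j=0}^{N-1}(-1)^jc_j\,\xi^{N-1-j}\,\pi^*u^{\otimes N}\in H^{-1}\big(\Pp,\pi^*\Ph^{\boxtimes N}[N-1]\big)
\]
is non-zero by the projective bundle formula. But $\xi v=\pm c_N\,\pi^*u^{\otimes N}=0$, which contradicts hard Lefschetz.
\end{proof}

We restate this in terms of intersection numbers. Let $W$ be an irreducible, possibly singular, projective variety of dimension $n+1$ with a morphism $f$ to a surface $B$. The intersection cohomology $\IH(W)$ is a module over $H(B)$, and its duality pairing $[\ ,\ ]$ is compatible with this structure. Let $\eta\in H^4(B)$ be the class of a point. For $A\in H^2(B)$ and $u,v\in\IH^n(W)$ we set
\[
I_A(u,v)=[Au,v]\qquad\text{and}\qquad K=\ker\big(\eta:\IH^n(W)\to\IH^{n+4}(W)\big)\; .
\]

\begin{prop} \label{3.3}
Let $A_0,A_1$ be polarizations of $B$. Assume that for some $u\in K$ we have $I_{A_1}(u,\cdot)=\lambda I_{A_0}(u,\cdot)$ and $I_{A_0}(u,\cdot)\ne0$ as linear forms on $K$. Then $\lambda$ is not imaginary quadratic.
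\end{prop}

\begin{proof}
The decomposition theorem gives $\IH^{n+1+j}(W)=\bigoplus_iH^{j-i}(B,\Ph_i)$, compatibly with the action of $H(B)$. The class $\eta$ is a multiple of $A_0^2$. Hence it maps $H^{-2}(B,\Ph_i)$ isomorphically to $H^2(B,\Ph_i)$, and it kills the other degrees. It follows that
\[
K=\bigoplus_{j\ge-1}H^j(B,\Ph_{-1-j})\; .
\]
By duality, the annihilator of $K$ in $\IH^{n+2}(W)$ is $\eta\,\IH^{n-2}(W)=H^2(B,\Ph_{-1})$. Let $u_0$ be the component of $u$ in $H^{-1}(B,\Ph_0)$. For any $A\in H^2(B)$, the class $Au$ is the sum of $Au_0\in H^1(B,\Ph_0)$ and an element of $H^2(B,\Ph_{-1})$. So $I_A(u,\cdot)$ vanishes on $K$ if and only if $Au_0=0$. Thus $u_0\ne0$ and $A_1u_0=\lambda A_0u_0$, and Lemma \ref{3.2} applies.
\end{proof}

\section{Primitive parts of algebraic classes} \label{sec:4}

In this section $X$ has dimension $n$, and $L$ is the class of a very ample line bundle $\mathcal{O}(1)$. We need two geometric lemmas.

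\begin{lemma} \label{4.1}
Let $\alpha\in H^{2c}(X)$ be algebraic, where $n/2\le c<n$. Then there is a smooth connected closed subvariety $Z\subset X$ with $[Z]=r\alpha+r'L^c$ for some $r\in\Q^{\times}$ and $r'\in\Q$.
\end{lemma}

\begin{proof}
A positive multiple $m\alpha$ is the Chern character of an element of $K_0(X)$. Every vector bundle is a quotient of a sum of bundles $\mathcal{O}(j)$. So modulo the classes of the $\mathcal{O}(j)$, every element of $K_0(X)$ is the class of a vector bundle. We obtain a vector bundle $E$ with $\ch_j(E)\in\Q L^j$ for $j<c$ and $\ch_c(E)\in m\alpha+\Q L^c$. These conditions survive twisting and adding trivial summands. Hence we may assume that $E$ has rank $b>c$ and that $E(-1)$ is globally generated. By Newton's formulas, $c_c(E)\in\pm(c-1)!\,m\alpha+\Q L^c$.

The bundle $E'=E\boxtimes\mathcal{O}(1)$ on $X\times\Pp^{b-c}$ is a quotient of a sum of copies of a very ample line bundle. So its sections generate the $1$-jets at every point, and the zero scheme $Z$ of a general section is smooth of dimension $n-c\ge1$. Let $U$ be its complement. In $\Pp(E')$ the section defines an ample divisor, whose affine complement is an $\mathbb{A}^{b-1}$-bundle over $U$. Artin vanishing and duality give $H^j_c(U)=0$ for $j\le n-c$. Hence $Z$ is non-empty and connected.

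The section is a general map $\mathcal{O}^{b-c+1}\to E$, and the fibres of $Z\to X$ are the projectivized kernels. The locus where the kernel has dimension at least two has codimension $2(c+1)>n$, so it is empty. Thus $Z\to X$ is a closed immersion. The class of its image is the push-forward of $c_b(E')$, which is $c_c(E)$.
\end{proof}

\begin{lemma} \label{4.2}
Let $Z\subset X$ be smooth and connected of dimension $m\ge1$. For large $d$, let $Y$ be a general divisor in $|\mathcal{O}(d)|$ containing $Z$.

{\rm a)} If $n>2m$, then $Y$ is smooth.

{\rm b)} If $n=2m\ge4$, then $Y$ has finitely many singular points, and $H_n(Y)$ is spanned by $[Z]$ and $H^{n-2}(X)\cap[Y]$.
\end{lemma}

\begin{proof}
Let $\tilde X$ be the blow-up of $X$ in $Z$, with exceptional divisor $F$. For large $d$ the sheaf $\mathcal{I}_Z(d)$ is globally generated and $dL-F$ is very ample. So the strict transform $\tilde Y$ is a smooth ample divisor meeting $F$ transversally. In particular $Y\setminus Z$ is smooth. The singular points of $Y$ on $Z$ are the zeroes of the section of $N_{Z/X}^{\vee}(d)$ induced by the equation of $Y$. These sections generate that bundle, whose rank is $n-m$. This proves a) and the first part of b).

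Now map the Gysin sequence
\[
H^{n-2}(\tilde X)\to H^{n-2}(X\setminus Z)\to H^{n-3}(F)\to H^{n-1}(\tilde X)
\]
to the one for the divisor $F\cap\tilde Y$ in $\tilde Y$. By weak Lefschetz, restriction is bijective on the first and third term and injective on the fourth. Hence it is surjective on the second. Moreover $H^{n-2}(X)\to H^{n-2}(X\setminus Z)$ is surjective, since $H^{n-1}_Z(X)=0$. So $H^{n-2}(X)$ surjects onto $H^{n-2}(Y\setminus Z)=H_n(Y\setminus Z)$. We conclude with the exact sequence $H_n(Z)\to H_n(Y)\to H_n(Y\setminus Z)$.
\end{proof}

In the next statement the class $a$ need not be algebraic, and a priori $Q(a)$ is only an $l$-adic number.

\begin{prop} \label{4.3}
Let $X$ be a polarized variety of dimension $n=2c$, and let $a\in P^n(X)$ be the primitive part of an algebraic class $\alpha\in H^n(X)$. Then $Q(a)=(-1)^c\int a^2$ is not a negative rational number.
\end{prop}

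\begin{proof}
Assume that it is. Then $n>0$. Using \ref{2.4}, replace $X$ by $X\times\Pp^n\times\Pp^n$ and $\alpha$ by $\alpha\otimes s$. Now $n\ge6$, and there is an algebraic class $e\in P^n(X)$ such that $\int ea=0$ and such that $\int e^2$ and $\int a^2$ are non-zero rational numbers of opposite signs. Nothing changes if $L$ is replaced by a positive multiple.

By Lemma \ref{4.1} there are smooth connected $Z_1,Z_2\subset X$ of dimension $c$ whose classes have primitive parts
\[
a_1=r_1(e+a)\quad\text{and}\quad a_2=r_2(e-a)\quad\text{with }r_1,r_2\in\Q^{\times}\; .
\]
Replacing $L$ by a large multiple $dL$, we may assume that $Z_i$ lies on a divisor $Y_i\in|\mathcal{O}(1)|$ as in Lemma \ref{4.2} b), and that the integers
\[
\nu_i=\int_{Z_i}c(N_{Z_i/X})\,(1+L)^{-1}
\]
are non-zero. Here $c(\ )$ is the total Chern class, and $\nu_i$ is a polynomial of exact degree $c$ in $d$.

\smallskip
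{\it A family over a surface.} Fix two points $b_1,b_2\in\Pp^2$. Among the sections of $\mathcal{O}(1)\boxtimes\mathcal{O}(3)$ on $X\times\Pp^2$ which restrict to a given equation of $Y_i$ over $b_i$, choose a general one, $G$. Its divisor $W_0$ is smooth. Indeed, away from the fibres over the $b_i$ these sections realize all $1$-jets. Over $b_i$ only the finitely many singular points $x$ of $Y_i$ matter, and there the derivative $G'(x,b_i)$ in the direction of $\Pp^2$ is non-zero.

Let $B$ be the blow-up of $\Pp^2$ in $b_1,b_2$, with exceptional curves $E_1,E_2$. Consider
\[
f:W=W_0\times_{\Pp^2}B\longrightarrow B\; .
\]
Then $W$ is a divisor of class $L+3h$ in $X\times B$, and $f^{-1}(E_i)=Y_i\times E_i$. Outside $T=Y_1\times E_1\cup Y_2\times E_2$ the projection $W\to W_0$ is an open immersion. So $W$ is irreducible of dimension $n+1$. A point $(x,y)\in Y_i\times E_i$ is singular on $W$ only if $x$ is singular on $Y_i$ and $y$ is the direction killed by $G'(x,b_i)$. Hence the smooth locus $W^{\circ}$ has finite complement, and
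\[
\IH^n(W)=H^n(W^{\circ})=H_{n+2}(W)\; ,\qquad\IH^{n+2}(W)=H_c^{n+2}(W^{\circ})\; .
\]
If a curve $C\subset B$ avoids the images of the singular points, then
\begin{equation} \label{eq:IC}
I_{[C]}(u,v)=\int_{f^{-1}(C)}u\cup v\; .
\end{equation}
The classes of such curves span $H^2(B)$.

\smallskip
{\it The space $K$.} Let $\beta_i\in\IH^n(W)$ be the class of $Z_i\times E_i$. Let $K_0\subset\IH^n(W)$ be spanned by the classes supported on a fibre of $f$ and by the products $Dy$ with $D\in H^2(B)$ and $y\in H^{n-2}(X\times B)$. We claim that
\begin{equation} \label{eq:K}
K=P^n(X)+\oQ_l\beta_1+\oQ_l\beta_2+K_0\quad\text{and}\quad I_A(K,K_0)=0\ \text{ for all }A\; .
\end{equation}
Let $u\in H_{n+2}(W)$. By weak Lefschetz, its push-forward to $H_{n+2}(W_0)=H^n(W_0)$ is the restriction of some $u'\in H^n(X\times\Pp^2)$. The class $u-u'|_W$ vanishes on $W\setminus T$, so it comes from
\[
H_{n+2}(T)=\bigoplus_i\;\big(H_n(Y_i)\otimes[E_i]\;\oplus\;H_{n+2}(Y_i)\otimes[\text{point}]\big)\; .
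\]
By Lemma \ref{4.2} b), it follows that $\IH^n(W)$ is spanned by $H^n(X)$, $\beta_1$, $\beta_2$ and $K_0$.

A class supported on a fibre is killed by $H^2(B)$, by \eqref{eq:IC} and duality. A product $Dy$ is killed by $\eta$, and $I_A(v,Dy)=(A\cdot D)[\eta v,y]=0$ for $v\in K$. So $K_0\subset K$ and $I_A(K,K_0)=0$. A general line avoids $E_i$, so $h\beta_i=0$ and $\beta_i\in K$. Finally let $x\in H^n(X)$. For $y\in H^{n-2}(X)$ we have $[\eta x,y]=\int_XLxy$, so $x\in K$ implies $Lx=0$. Conversely, the Gysin map from $H^{n+4}(W_0)$ to $H(X\times\Pp^2)$ is injective by weak Lefschetz, and it sends $\eta x$ to $\eta Lx$. So $Lx=0$ implies $x\in K$. This proves \eqref{eq:K}.

\smallskip
{\it The forms $I_A$.} Write $A=th-\delta_1E_1-\delta_2E_2$. For $x,y\in P^n(X)$ we find
\[
I_A(x,y)=3t\int xy\; ,\qquad I_A(x,\beta_i)=\delta_i\int xa_i\; ,
\]
\[
I_A(\beta_1,\beta_2)=0\; ,\qquad I_A(\beta_i,\beta_i)=\delta_i\nu_i\; .
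\]
The first two are computed on $X\times B$. For the last, use \eqref{eq:IC} and the self-intersection formula on $W^{\circ}$. We have $A\cdot E_i=\delta_i$, and over a general point of $E_i$ the normal bundle of $Z_i\times E_i$ in $W$ has total Chern class $c(N_{Z_i/X})(1+L)^{-1}$.

For $x\in P^n(X)$ set
\[
u_x=x-\sum_i\frac{\int xa_i}{\nu_i}\,\beta_i\qquad\text{and}\qquad T_Ax=3t\,x-\sum_i\delta_i\,\frac{\int xa_i}{\nu_i}\,a_i\; .
\]
Then for all $A$ and all $y\in P^n(X)$ we have
\begin{equation} \label{eq:T}
I_A(u_x,\beta_i)=0\qquad\text{and}\qquad I_A(u_x,y)=\int(T_Ax)\,y\; .
\end{equation}
The operator $T_A$ is linear in $A$, and for rational $A$ it preserves the plane $V=\Q e\oplus\Q a$. Let $D$ be the class with $t=0$, $\delta_1=\nu_1/r_1^2$ and $\delta_2=-\nu_2/r_2^2$. Then
\[
T_Dx=-2\Big(\int xe\Big)a-2\Big(\int xa\Big)e\; .
\]
So $T_D^2$ acts on $V$ as the negative scalar $4\int e^2\int a^2$, and $T_D|_V$ has non-real eigenvalues.

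For small rational $\varepsilon>0$ the class $A_0=h-\varepsilon(E_1+E_2)$ is ample, and $T_{A_0}|_V$ is close to $3\cdot\id$. Hence the rational $2\times2$ matrix $T_{A_0}^{-1}T_D|_V$ has an imaginary quadratic eigenvalue $\mu\in\oQ_l$. Let $x\in V\otimes\oQ_l\subset P^n(X)$ be an eigenvector. For small rational $\varepsilon'>0$ the class $A_1=A_0+\varepsilon'D$ is ample, and
\[
T_{A_1}x=(1+\varepsilon'\mu)\,T_{A_0}x\; ,\qquad T_{A_0}x\neq0\; .
\]
By \eqref{eq:K} and \eqref{eq:T}, the class $u_x$ satisfies the hypotheses of Proposition \ref{3.3} with $\lambda=1+\varepsilon'\mu$. This is a contradiction.
\end{proof}

\section{A real place} \label{sec:5}

Let $M(X)$ be the set of those $x\in H(X)$ for which there are a polarized variety $X'$ and a standard algebraic class $\Delta$ on $X'$ such that $x\otimes\Delta$ is algebraic on $X\times X'$. Here $X$ may be disconnected. Tensor products of standard algebraic classes are standard and algebraic. It follows that $M(X)$ is a graded $\Q$-subspace of the even cohomology containing the algebraic classes. The spaces $M(X)$ are stable under external products, pull-backs and push-forwards, hence under cup-products and composition of correspondences. In particular
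\[
R=M(\text{point})\subset\oQ_l
\]
is a $\Q$-algebra.

The K\"unneth projectors $p_k$ of a variety over $\oF_p$ are algebraic by \cite{KM}. For a polarized variety of dimension $n$ and $j<n$, let $\theta_j$ be the inverse of $L^{n-j}:H^j(X)\to H^{2n-j}(X)$, extended by zero to the other degrees.

\begin{lemma} \label{5.1}
The operators $\theta_j$, $\Lambda$ and $\ast$, and the maps which send a class to its primitive components, are induced by elements of $M(X\times X)$.
\end{lemma}

\begin{proof}
For $x=x_0+Ly$ of degree $i\le n$ with $x_0$ primitive, we have $y=\theta_{i-2}L^{n-i+1}x$. By induction, all the operators in question lie in the $\Q$-algebra generated by $L$, the $p_k$ and the $\theta_j$. So it suffices to treat $\theta_j$, and for this we use Cramer's rule.

Put $V=H^{2n-j}(X)$ and $V^{\vee}=H^j(X)$. We may assume that $b=\dim V>0$. The K\"unneth component $\gamma\in V^{\vee}\otimes V$ of the diagonal is algebraic. So is the class $\delta\in V\otimes V$ of the correspondence $L^{n-j}p_j$. It is non-degenerate, and up to sign its inverse $\delta^{-1}\in V^{\vee}\otimes V^{\vee}$ is the class of $\theta_j$. A permutation of tensor factors $V$ and $V^{\vee}$ is induced, up to sign, by a permutation of the factors of a power of $X$. Hence it preserves algebraic classes.

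In $\delta^{\otimes b}$, antisymmetrize the $b$ first factors, and separately the $b$ second factors. This gives an algebraic class $\Delta$ on $X^{2b}$. It is the determinant of $\delta$, so it is non-zero. Do the same with the $2b$ factors $V$ of $\gamma\otimes\gamma\otimes\delta^{\otimes(b-1)}$, where the two factors $V$ of $\gamma\otimes\gamma$ take the place of one copy of $\delta$. This produces the cofactors of $\delta$, so the result is $\pm b^{-1}\,\delta^{-1}\otimes\Delta$. Thus $\delta^{-1}\otimes\Delta$ is algebraic.

It remains to see that $\Delta$ is standard. Choose a basis of each $P^i(X)$ which for $(\ ,\ )$ is orthonormal if $i$ is even and symplectic if $i$ is odd. Let $H_{\Q}$ be the $\Q$-structure on $H(X)$ which these bases generate under $L$. It is stable under $\Lambda$ and $\ast$. Both $(\ ,\ )$ and the Poincar\'e pairing are rational on it, and so $\delta\in H_{\Q}\otimes H_{\Q}$. Let $J$ be the automorphism of $H_{\Q}$ which commutes with $L$, is the identity in even degrees, and sends each pair $v,v'$ of symplectic basis vectors with $(v,v')=1$ to $v',-v$. Then $(x,Jy)$ is symmetric and positive definite on $H_{\Q}$. Moreover $J$ commutes with $\Lambda$ and $\ast$, and $J^2=(-1)^k$ in degree $k$. By \ref{2.1}, the invariants of $J^{\otimes2b}$ in $H_{\Q}^{\otimes2b}$ form a standard subspace. Since $J$ preserves the Poincar\'e pairing, $J\otimes J$ fixes $\delta$. Hence $\Delta$ lies in this subspace.
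\end{proof}

By the lemma we have $Q(x)\in R$ for $x\in M(X)$. Let $\Sigma\subset R$ be the set of finite sums $\sum_ir_iQ(x_i)$, where $r_i\in\Q_{>0}$ and $x_i\in M(X_i)$ for polarized varieties $X_i$. It is closed under addition, and by \ref{2.1} under multiplication. Taking $X_i$ to be a point, we see that it contains all squares of $R$.

\begin{prop} \label{5.2}
The set $\Sigma$ does not contain $-1$.
\end{prop}

\begin{proof}
Assume that $-1=\sum_ir_iQ(x_i)$. By \ref{2.1} and Lemma \ref{5.1} we may take the $x_i$ homogeneous and primitive, and by \ref{2.3} of middle degree $n_i$. After tensoring with the class $1^{\sharp}$ on $\Pp^1\times\Pp^1$ we have $n_i>0$. Take $s_i$ and $e_i$ as in \ref{2.4} and put $y_i=x_i\otimes s_i$. Then $y_i$ is orthogonal to $e_i$, and
\[
-1=\sum_{i=1}^Nr_i'\,Q(y_i)/Q(e_i)\qquad\text{with }r_i'\in\Q_{>0}\; .
\]
Each $r_i'$ is a sum of rational squares. Repeating and rescaling the $y_i$, we may therefore assume that all $r_i'=1$. The class
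\[
y=\sum_{i=1}^Ne_1\otimes\cdots\otimes e_{i-1}\otimes y_i\otimes e_{i+1}\otimes\cdots\otimes e_N
\]
lies in $M(Y)$, where $Y$ is the product of the varieties carrying the $y_i$. It is primitive of middle degree. Its summands are orthogonal, so $Q(y)=-\prod_iQ(e_i)$ is a negative rational number.

Choose a standard algebraic class $\Delta$ on some $X'$ such that $y\otimes\Delta$ is algebraic. Let $L^j\Delta_0\ne0$, with $\Delta_0$ primitive, be a term of the Lefschetz decomposition of $\Delta$, and put $m=\dim X'-\deg\Delta_0$. The standard class $\Delta\otimes h^{m-j}$ has middle degree on $X'\times\Pp^m$. Its intersection number with the primitive class $\Delta_0^{\sharp}$ is $\pm\int L^m\Delta_0^2\ne0$. So its primitive part $\Delta'$ is non-zero, and $Q(\Delta')\in\Q_{>0}$.

The class $y\otimes\Delta\otimes h^{m-j}$ is algebraic of middle degree. Since $Ly=0$, its primitive part is $y\otimes\Delta'$. Now $Q(y\otimes\Delta')=Q(y)Q(\Delta')$ is a negative rational number, contrary to Proposition \ref{4.3}.
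\end{proof}

\begin{theorem} \label{5.3}
There is a ring homomorphism $\varphi:R\to\R$ such that $\varphi(Q(x))\ge0$ for all polarized varieties $X$ and all $x\in M(X)$.
\end{theorem}

\begin{proof}
By the Artin--Schreier theorem for rings \cite[\S\,4.3]{BCR}, a subset of a commutative ring which is closed under sums and products, and contains the squares but not $-1$, becomes non-negative under some homomorphism to an ordered field. Let $\psi$ be such a homomorphism for $\Sigma\subset R$. We will show that every value of $\psi$ lies between two integers. Then $\varphi(t)=\sup\{r\in\Q\mid r\le\psi(t)\}$ is a homomorphism as required.

Call $x\in M(X)$ \emph{bounded} if $\psi(Q(x))$ is less than some integer. Since $\psi\circ Q$ is positive semidefinite, the bounded classes form a $\Q$-vector space, and orthogonal summands in $M(X)$ of a bounded class are bounded. It suffices to show that algebraic classes are bounded. Indeed, for $t\in R$ some class $t\Delta$ with $\Delta$ standard is algebraic, and $Q(t\Delta)=t^2Q(\Delta)$.

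Let $z$ be the class of an $m$-dimensional cycle on a polarized variety $X$ of dimension $n$. We use induction on $m$, and for fixed $m$ on $n$. For $m=0$ we have $z\in\Q L^n$. Let $m\ge1$ and write
\[
z=\sum_{j\le\min(m,n-m)}L^{n-m-j}z_j\qquad\text{with }z_j\in P^{2j}(X)\cap M(X)\; .
\]
The class $Lz$ is bounded by induction, and its primitive components are the $z_j$ with $j<m$. So these are bounded, which settles the case $n<2m$. If $n=2m$, then the number
\[
\int z^2=\sum_j(-1)^j(n-2j)!\,Q(z_j)
\]
is rational. Hence $z_m$ is bounded too.

Let $n>2m$. By Lemma \ref{4.1} we may assume that $z=[Z]$ with $Z$ smooth and connected. By Lemma \ref{4.2} a), $Z$ lies on a smooth divisor $i:Y\hookrightarrow X$ of class $dL$. We polarize $Y$ by $L$. The class $z'$ of $Z$ on $Y$ is bounded by induction, and so is its component $z'_m\in P^{2m}(Y)$. Put $x=i^*z_m$. We have $i_*(L^{n-2m}x)=dL^{n-2m+1}z_m=0$, so $x$ is primitive by weak Lefschetz. Moreover
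\[
\int_YL^{n-1-2m}z'_m\,x=\int_Yz'x=\int_Xz\,z_m=\int_XL^{n-2m}z_m^2=\frac1d\int_YL^{n-1-2m}x^2\; .
\]
Thus $z'_m-x/d$ is orthogonal to $x$, and therefore $x$ is bounded. Since $Q(x)=d(n-2m)Q(z_m)$, the class $z_m$ is bounded as well.
\end{proof}

\section{Construction of the cohomology theory} \label{sec:6}

We use the following theorem of Doplicher and Roberts \cite[Theorem 6.1]{DR}, see also \cite{Mu}.

\begin{punkt} \label{6.1}
Let $\Th$ be an essentially small $\C$-linear symmetric monoidal category with finite dimensional $\Hom$-spaces and $\End(1)=\C$. Assume that it has an antilinear involution $\dagger:\Hom(V,W)\to\Hom(W,V)$ which reverses composition and respects $\otimes$, such that the constraints are unitary and $f^{\dagger}f=0$ only for $f=0$. Assume that orthogonal direct sums and images of self-adjoint idempotents exist. Finally, assume that every object $V$ has a conjugate. This is an object $\overline{V}$ with a morphism $r:1\to\overline{V}\otimes V$ such that, if $\overline{r}$ is the composite of $r$ with the symmetry,
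\[
(\overline{r}^{\dagger}\otimes\id)(\id\otimes r)=\id_V\qquad\text{and}\qquad(r^{\dagger}\otimes\id)(\id\otimes\overline{r})=\id_{\overline{V}}\; .
\]
Then there is a $\C$-linear symmetric monoidal functor $\omega$ from $\Th$ to finite dimensional Hilbert spaces which carries $\dagger$ to the adjoint and whose tensor structure is unitary.
\end{punkt}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Mh$ be the following $\Q$-linear category. Its objects are the polarized varieties, not necessarily connected. A morphism from $X$ to $Y$ is a linear map $H(X)\to H(Y)$ induced by an element of $M(X\times Y)$. Such maps commute with the parity operator $\kappa=\sum_k(-1)^kp_k$. Disjoint unions are direct sums, and products give a tensor product with $\End(1)=R$. As the symmetry we take the flip $x\otimes y\mapsto y\otimes x$ \emph{without} signs. It is a morphism because the $p_k$ are. Thus $H$ is a faithful symmetric monoidal functor from $\Mh$ to ordinary vector spaces.

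By Lemma \ref{5.1}, the form $(\ ,\ )$ is a morphism $\ev:X\otimes X\to1$. For a morphism $f$, define $f^{\dagger}$ by $(fx,y)=(x,f^{\dagger}y)$. This is the transposed correspondence composed on both sides with $\ast$, so it is a morphism. By \ref{2.1}, $\dagger$ is an involution which respects $\otimes$, and the constraints are unitary. Computing in a basis of $H(X)$ which is orthonormal in even degrees and symplectic in odd degrees, one finds
\begin{equation} \label{eq:ev}
(\ev\otimes\id)(\id\otimes\ev^{\dagger})=\kappa\; ,\qquad\text{flip}\circ\ev^{\dagger}=(\kappa\otimes\id)\,\ev^{\dagger}=(\id\otimes\kappa)\,\ev^{\dagger}\; ,
\end{equation}
and $\Tr f=\ev\,(f\otimes\id)\,\ev^{\dagger}$ for the ordinary trace of an endomorphism $f$. In particular $\Tr f\in R$, and for every morphism $f$ we have
\[
\Tr(f^{\dagger}f)=Q\big((f\otimes\id)\,\ev^{\dagger}(1)\big)\in\Sigma\; .
\]

Tensor the $\Hom$-spaces of $\Mh$ over $\Q$ with $\C$. Extend $\dagger$ antilinearly and $\tau=\varphi\circ\Tr$ linearly, with $\varphi$ from Theorem \ref{5.3}. Then $\tau(g^{\dagger}f)$ is a positive semidefinite hermitian form on $\Hom(X,Y)\otimes\C$. It has finite rank, because Gram determinants of size greater than $\dim H(X)\cdot\dim H(Y)$ vanish already in $R$. Its null space consists of the $f$ with $\tau(gf)=0$ for all $g$. The null spaces are stable under composition and under $\dagger$, since $\tau$ is a trace. They are stable under $\otimes$, since $\tau(f\otimes g)=\tau(f)\tau(g)$.

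Divide by the null spaces and adjoin images of the self-adjoint idempotents. The resulting category $\Th$ satisfies the hypotheses of \ref{6.1}. Indeed, by \eqref{eq:ev} we may take $\overline{X}=X$ and $r=\ev^{\dagger}$, and direct summands inherit conjugates. We obtain a $\Q$-linear symmetric monoidal functor $\omega$ from $\Mh$ to Hilbert spaces which respects adjoints. On $\End(1)=R$ it is $\varphi$. Symmetric monoidal functors preserve traces, so
\begin{equation} \label{eq:tr}
\Tr\omega(f)=\varphi(\Tr f)\; .
\end{equation}

Set $\Hh(X)=\omega(X)$ and $\Hh^k(X)=\omega(p_k)\Hh(X)$. For two polarizations of $X$, the identity of $H(X)$ is an isomorphism in $\Mh$, and we use it to identify the resulting vector spaces. Pull-backs, push-forwards, cup-products, trace maps and cycle classes in $l$-adic cohomology are morphisms of $\Mh$. Applying $\omega$ defines them for $\Hh$, and all identities between them are inherited. The K\"unneth formula holds because $\omega$ is monoidal. By \eqref{eq:ev}, the bilinear form $\omega(\ev)(x\otimes y)=\int x\cup\omega(\ast)y$ is non-degenerate, which gives Poincar\'e duality. So $\Hh^{\bullet}$ is a Weil cohomology.

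For an algebraic correspondence $\Gamma$ of degree zero, the numbers $\Tr(\Gamma^mp_k)$ with $m\ge0$ are rational, by the Lefschetz trace formula. Hence \eqref{eq:tr} gives \ref{1.2}.

The map $\omega(\theta_k)$ is inverse to $L^{n-k}$ on $\Hh^k(X)$, which is hard Lefschetz. If $i:Y\hookrightarrow X$ is a smooth hyperplane section of class $L$ and $k\le n-1$, then $\omega(\theta_kL^{n-1-k}i_*)$ is a left inverse of $i^*$ on $\Hh^k(X)$. For $k<n-1$ the map $i^*$ is then bijective by \ref{1.2}. This proves \ref{1.3}. It also follows that $\omega$ respects Lefschetz decompositions, so that $\omega(\ast)$ is the operator \eqref{eq:star} for $\Hh$. We again write $(x,y)=\int x\cup\ast y$ on $\Hh(X)$.

Let $\langle\ ,\ \rangle$ be the scalar product of $\omega(X)$, linear in the first variable. Define an antilinear map $\sigma$ by
\[
\langle x,y\rangle=(x,\sigma y)\; .
\]
For a morphism $f$ of $\Mh$, the map $\omega(f^{\dagger})$ is adjoint to $\omega(f)$ for both forms. Hence $\sigma$ commutes with $\omega(f)$. In particular $\sigma$ preserves the grading and does not depend on the polarization, and \ref{1.4} holds by definition. Both forms are multiplicative on products, so $\sigma_{X\times Y}=\sigma_X\otimes\sigma_Y$. On $\omega(1)=\C$ the map $\sigma$ is complex conjugation. This gives all of \ref{1.1} except the value of $\sigma^2$.

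Let $G$ be the matrix of $(\ ,\ )$ in an orthonormal basis of $\Hh^k(X)$. Then $\sigma y=G^{-1}\overline{y}$. Since $\omega(\ev^{\dagger})$ is the adjoint of $\omega(\ev)$, its matrix is $\overline{G}$. So the first equation in \eqref{eq:ev} reads $G\overline{G}=(-1)^k$. Therefore $\sigma^2=(\overline{G}G)^{-1}=(-1)^k$.
\end{proof}

\section{Consequences and remaining problems} \label{sec:7}

Cycle classes are fixed by $\sigma$. Hence \ref{1.4} contains the Hodge standard conjecture for the theory $\Hh^{\bullet}$, for all varieties. Since \ref{1.4} holds on the entire cohomology, the argument of \cite{S} can also be carried out in characteristic $p$.

\begin{cor} \label{7.1}
Let $f$ be an endomorphism of a polarized variety $X$ with $f^*L=qL$, where $q>0$. Then $q^{-k/2}f^*$ is a unitary operator on $\Hh^k(X)$. In particular, Frobenius acts semisimply on $\Hh^k(X)$.
\end{cor}

\begin{proof}
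The map $f^*$ commutes with $\sigma$ and multiplies $\int$ by $q^n$, where $n=\dim X$. By \eqref{eq:star} we have $f^*\circ\ast=q^{n-k}\ast\circ f^*$ on $\Hh^k(X)$. Hence $\langle f^*x,f^*y\rangle=q^k\langle x,y\rangle$.
\end{proof}

By \ref{1.2}, the $l$-adic eigenvalues of $f^*$ then have absolute value $q^{k/2}$. This consequence is due to Xie \cite{X}. For Frobenius it is Deligne's theorem, of which we obtain no new proof, since the results on purity were used above.

Next, the parity argument of Serre and Deninger can be reversed. It gives a restriction on $l$-adic cohomology which is classical in degree one.

\begin{cor} \label{7.2}
Let $D$ be a simple algebra of dimension $d^2$ over its centre, a number field $F$. Assume that $D$ acts on $H^k(X)$ by algebraic correspondences, not necessarily unitally. Assume that $F$ has a real place at which $D$ is ramified if $k$ is even, and split if $k$ is odd. Then the dimension of $D\cdot H^k(X)$ is divisible by $2d\,[F:\Q]$.
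\end{cor}

\begin{proof}
Through $\omega$, the algebra $D$ acts on $\Hh^k(X)$ with the same character, and it commutes with $\sigma$. This character is rational. So all simple $D\otimes\C$-modules occur with the same multiplicity $m$, and the dimension in question is $md\,[F:\Q]$. The summand belonging to the given real place $v$ is $\sigma$-stable of complex dimension $md$. If $k$ is even, its real form is a module over $D_v=M_{d/2}(\mathbb{H})$, whose simple module has real dimension $2d$. If $k$ is odd, an idempotent of rank one in $D_v=M_d(\R)$ cuts out a quaternionic space of complex dimension $m$. In both cases $m$ is even.
\end{proof}

\begin{punkt} \label{7.3}
We also obtain the formalism of \cite[\S\,2]{D2} in characteristic $p$, in all dimensions and with values in $K_{\R}$. Let $X_0$ be a model of $X$ over $\F_q$, with Frobenius $\Phi$. Apply the construction of \cite[\S\,4]{D1} to $\Hh^{\bullet}$ in place of $l$-adic cohomology. That is, let $H^k(X_0,\Ch)$ be the space of finite sums
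\[
g(t)=\sum_{\alpha\in\C}e^{\alpha t}v_{\alpha}\qquad\text{with }t\in\R,\quad v_{\alpha}\in\Hh^k(X),\quad\Phi^*v_{\alpha}=q^{\alpha}v_{\alpha}\; .
\]
The operator $\theta=d/dt$ is a derivation for the pointwise cup-product, and it commutes with the pointwise action of $\sigma$. By \ref{1.2} and Corollary \ref{7.1},
\[
\mathrm{ord}_{s=\alpha}\,\zeta_{X_0}(s)=\sum_k(-1)^{k+1}\dim H^k(X_0,\Ch)^{\theta=\alpha}\; .
\]
In degree $2n$, let $\tr g$ be the coefficient of $e^{nt}$ in $\int g(t)$. In degree $k$, define an antilinear operator by $(\star g)(t)=e^{(n-k)t}\ast\sigma g(t)$. Then $\star^2=(-1)^k$, and $\tr(g\cup\star g')$ is the mean value of the periodic function $e^{-kt}\langle g(t),g'(t)\rangle$. So it is a scalar product, and $\theta-k/2$ is skew-symmetric for it. For $n=k=1$ this has the form of property 2.7 in \cite{D2}.
\end{punkt}

Our theory depends on the choice of $l$ and of $\varphi$, and we have not shown that different choices give isomorphic theories. Nor does Theorem \ref{main} imply the standard conjectures for $l$-adic cohomology. The operator $\Lambda$ has not been proved algebraic, and a non-zero $l$-adic cycle class might vanish in $\Hh^{\bullet}$. As for Scholze's conjecture, there is now a theory at every place of $\Q$, and the problem of gluing them to one with values in $\Kt_{\Q}$ remains. It would also be interesting to find a complex, made from $X$ alone, which computes $\Hh^{\bullet}(X)$. Such a complex might suggest the twisted leafwise cohomology which is asked for in \cite{D2} for number rings.

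\end{document}
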